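\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\ee}{\epsilon}\newcommand{\Om}{\Omega}\newcommand{\la}{\lambda}
\newcommand{\DF}{\mathrm{DF}}\newcommand{\Aut}{\mathrm{Aut}}

\title{Lower bounds for the $K$-energy on projective bundles and toric bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

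Extremal K\"ahler metrics go back to Calabi \cite{Ca}. On the admissible bundles $M=\PP(\cO\oplus\cL)\to S$ of \cite{ACGT1}, their existence is decided by one polynomial $F_\Om$. H.~Li \cite{Li} showed that this polynomial also governs the energy functionals. Among admissible metrics, the modified $K$-energy is bounded from below exactly when $F_\Om\ge0$, and exactly when the modified Calabi energy has infimum zero. He expected a similar picture on toric manifolds. We remove two restrictions from his results and find the correct criterion on toric surfaces. Our main result, Theorem \ref{main}, says that on toric bundles even equivariant $K$-polystability does not force a lower bound.

We begin with conical metrics. Theorem 1.1 of \cite{Li} produces extremal metrics of large cone angle if a certain polynomial $G_x$ is positive. This hypothesis always holds, and the range of angles can be found exactly. The notation is explained in Section 2.

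\begin{theo}\label{cone}
On any admissible manifold, write the extremal polynomial of $\Om(x,\kappa)$ as $\kappa G+R$, with $G$ and $R$ independent of $\kappa$. Then $G$, which is a positive multiple of $G_x$, is positive on $(-1,1)$, and $\kappa_0=\sup_{(-1,1)}(-R/G)$ is finite. An admissible extremal metric of angle $2\pi\kappa$ exists if and only if $\kappa>\kappa_0$.
\end{theo}

For smooth classes, Theorem 1.4 of \cite{Li} remains true when the metrics are not required to be admissible. Tian and Zhang \cite[Section 3]{TZ} obtained such a lower bound for one particular fivefold.

\begin{theo}\label{adm}
For an admissible class $\Om=\Om(x,1)$ the following are equivalent:
\begin{enumerate}
\item[(1)] $F_\Om\ge0$ on $(-1,1)$;
\item[(2)] the modified $K$-energy is bounded from below on all $S^1$-invariant metrics in $\Om$;
\item[(3)] the infimum of the modified Calabi energy over these metrics is zero.
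\end{enumerate}
In this case the infimum in (2) is the number $I(F_\Om)$ given by \eqref{I}.
\end{theo}

X.~X.~Chen \cite[Conjecture 1.2]{Chen} asked whether, in every K\"ahler class, the $K$-energy is bounded from below exactly when the Calabi energy has infimum zero. For the anticanonical class of a Fano manifold the answer is yes, by C.~Li \cite{CLi}. Work of Hisamoto \cite{His} and Li--Wang \cite{LW} gives the ``only if'' part in general, and shows that the Calabi infimum vanishes in $K$-semistable ample classes. The ``if'' part fails: Tian and Zhang \cite{TZ} found a $K$-semistable toric surface on which the $K$-energy decreases logarithmically. We decide the question in every K\"ahler class of every toric surface.

Let $P$ be the moment polygon and $L$ Donaldson's linear functional \eqref{L}. If the zero line of an affine function $l$ meets the interior of $P$, we call that line a \emph{chord} and put $V(l)=L(l_+)$, where $l_+=\max(l,0)$. The chord is \emph{null} if $V(l)=0$. Let $\mathbf m(R)$ be the infimum of the $K$-energy over all K\"ahler potentials, invariant or not, within $d_1$-distance $R$ of a reference potential.

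\begin{theo}\label{toric}
For any K\"ahler class on a smooth compact toric surface, there are $c,C>0$ such that the following hold for large $R$.
\begin{enumerate}
\item[(1)] If $V\ge0$ and only finitely many chords are null, the $K$-energy is bounded from below.
\item[(2)] If $V\ge0$ and infinitely many chords are null, then $-C\log R\le\mathbf m(R)\le-c\log R$.
\item[(3)] If $V$ takes a negative value, then $-CR\le\mathbf m(R)\le-cR$.
\end{enumerate}
The infimum of the Calabi energy is zero in cases (1) and (2), and positive in case (3).
\end{theo}

A toric surface on which Chen's equivalence fails is never $K$-polystable, because Donaldson \cite{Do} proved that $K$-polystable toric surfaces have $K$-energy bounded from below on invariant metrics. J.~Liu \cite{Liu} has announced a $K$-polystable admissible fivefold with no constant scalar curvature metric, but its $K$-energy is also bounded from below \cite{TZ}. It is therefore natural to ask whether polystability restores the lower bound. We answer this for the equivariant notion, which is the one used for extremal metrics \cite{Sz1}.

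\begin{theo}\label{main}
In every dimension $N\ge7$ there is a smooth projective variety $X$, with an ample $\QQ$-line bundle $H$ and $\Aut^0(X)=(\CC^*)^3$, such that:
\begin{enumerate}
\item[(1)] every normal ample $\Aut^0(X)$-equivariant test configuration of $(X,H)$ has $\DF\ge0$, with equality only for product configurations;
\item[(2)] the $K$-energy in $2\pi c_1(H)$ is not bounded from below, even on torus-invariant metrics.
\end{enumerate}
\end{theo}

Equivariant $K$-semistability implies $K$-semistability \cite[Section 5]{TZ}, and the latter implies that the Calabi infimum is zero \cite[Corollary 1.3]{LW}. These two results give the following.

\begin{cor}
The manifold $(X,H)$ is $K$-semistable, equivariantly $K$-polystable, and has Calabi energy with infimum zero. Its $K$-energy has no lower bound.
\end{cor}

The variety $X$ is a blow-up of the product of a toric surface of type (2) with an admissible manifold whose extremal polynomial has an irrational double root $\la$. The significance of such roots was noticed in \cite{ACGT1}. We perturb Liu's numerical data, as presented in \cite{TZ}, but we do not use his theorem. The blow-up removes the degeneracy of the surface above the level $\la$ and keeps it below that level. Test configurations no longer see the degeneracy, while the $K$-energy still does.

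We do not prove strict positivity of $\DF$ for non-equivariant test configurations of $X$. We also do not treat cone angles other than $2\pi$ in Theorem \ref{adm}.

\section{Admissible metrics and toric bundles}

Let a compact torus $T$ act on a compact K\"ahler manifold. For a $T$-invariant potential $\varphi$, let $m_\varphi$ be the moment map, normalized to have a fixed image, and let $S_\varphi$ be the Riemannian scalar curvature. A smooth function $v$ on the moment image defines a functional $\mu_v$ by
$$\mu_v(0)=0,\qquad d\mu_v(\dot\varphi)=-\int\dot\varphi\,\bigl(S_\varphi-v(m_\varphi)\bigr)\,dV_\varphi .$$
The $K$-energy $\mu$ is the case where $T$ is trivial and $v$ is the average scalar curvature $\bar S$. Let $d_1,d_2$ be the $L^1$ and $L^2$ path distances on potentials. Convexity along geodesics (\cite{BB} for $\mu$, \cite{La} for $\mu_v$) and the formula for $d_p$ in \cite{Dar} give
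\begin{align}
\mu_v(\psi)&\ge\mu_v(\varphi)-\|S_\varphi-v(m_\varphi)\|_{L^2}\,d_2(\varphi,\psi),\label{sub2}\\
\mu(\psi)&\ge\mu(\varphi)-\|S_\varphi-\bar S\|_{L^\infty}\,d_1(\varphi,\psi).\label{sub1}
\end{align}

\subsection{Admissible metrics}
We follow \cite{ACGT1,Li}. The base $S$ is covered by a product of K\"ahler manifolds $(S_i,g_i)$ of dimension $d_i$ and constant scalar curvature $2d_is_i$. For $x_i\in(0,1)$ and $\kappa>0$, an admissible metric in $\Om(x,\kappa)$ has the form
$$g=\sum_i\frac{1+x_iz}{x_i}\,g_i+\frac{dz^2}{\Theta(z)}+\Theta(z)\theta^2 .$$
Put $p_c=\prod(1+x_iz)^{d_i}$ and $s(z)=\sum 2d_is_ix_i/(1+x_iz)$. The function $F=\Theta p_c$ is smooth on $[-1,1]$, positive inside, and satisfies
\begin{equation}\label{bc}
F(\pm1)=0,\qquad F'(\pm1)=\mp2\kappa p_c(\pm1).
\end{equation}
The scalar curvature is $s-F''/p_c$. The extremal polynomial $F_\Om$ is the unique solution of \eqref{bc} for which $v_0=s-F_\Om''/p_c$ is affine. An admissible extremal metric exists if and only if $F_\Om>0$ on $(-1,1)$.

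Now let $\kappa=1$ and $T=S^1$. The modified $K$-energy is $\mu_{v_0}$, and the modified Calabi energy is $\|S_\varphi-v_0(m_\varphi)\|_{L^2}^2$. Take $\Theta_c=1-z^2$ as reference. If $F_*$ satisfies \eqref{bc} and $v=s-F_*''/p_c$, the integration by parts in \cite[Section 4.2]{Li} gives, on admissible metrics,
\begin{equation}\label{admK}
\mu_v=C_1\int_{-1}^1\Bigl(p_c\log\frac{\Theta}{\Theta_c}+F_*\Bigl(\frac1\Theta-\frac1{\Theta_c}\Bigr)\Bigr)dz ,
\end{equation}
where $C_1>0$ depends only on the class. We set
\begin{equation}\label{I}
I(F)=C_1\int_{-1}^1\Bigl(p_c\log\frac{F}{p_c\Theta_c}+p_c-\frac F{\Theta_c}\Bigr)dz .
\end{equation}

\subsection{Toric bundles}
Let $P\subset\RR^n$ be an open Delzant polytope with primitive facet functions $h_j$ and lattice boundary measure $d\sigma$. A \emph{symplectic potential} is a function $u\in u_0+C^\infty(\bar P)$, where $u_0=\frac12\sum h_j\log h_j$, whose Hessian is positive on $P$ and on each open face.

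Let $\Sigma=\Sigma_1\times\dots\times\Sigma_d$ be a product of curves of genera $\gamma_i$, with $d=0$ allowed. Let $\ell_i$ be affine functions positive on $\bar P$, and let $t_i>0$ be such that $t_i\,d\ell_i$ is integral. These data give a toric bundle over $\Sigma$ and a K\"ahler class. Each symplectic potential defines a metric in this class, for which $\Sigma_i$ has area $2\pi t_i\ell_i(\xi)$ over $\xi\in P$; see \cite{ACGT2}, and \cite{Do} for $d=0$. Put $p=\prod\ell_i$ and $\tau_i=4(1-\gamma_i)/t_i$. On these metrics $\mu$ is a positive multiple of $\cF(u)-\cF(u_0)$, where
\begin{gather}
\cF(u)=-\int_Pp\log\det D^2u+L(u),\notag\\
L(f)=2\int_{\partial P}fp\,d\sigma-\int_P\Bigl(\bar S-\sum_i\frac{\tau_i}{\ell_i}\Bigr)fp .\label{L}
\end{gather}
The constant $\bar S$ is determined by $L(1)=0$. Convex functions on $\bar P$ are assumed continuous unless stated otherwise.

For a toric surface ($n=2$, $d=0$) we also write $L_K(f)=2\int_{\partial P}f\,d\sigma-\int_PKf$. The distance $d_q$ between two invariant potentials is a fixed multiple of the $L^q(P)$ distance between their symplectic potentials. If $u$ has scalar curvature $K$, then $L_K(u)=2|P|$ \cite{Do}. We need the following existence theorem.

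\begin{theo}[Chen--Li--Sheng \cite{CLS}]\label{CLS}
Let $P$ be a Delzant polygon, $\xi_0\in P$, and let $K\in C^\infty(\bar P)$ be positive on $\partial P$. Suppose that $L_K$ vanishes on affine functions and that, for some $\delta>0$, $L_K(f)\ge\delta\int_{\partial P}f\,d\sigma$ for all convex $f\ge f(\xi_0)=0$. Then some symplectic potential has scalar curvature $K$.
\end{theo}

\section{Existence of conical extremal metrics}

The proof below counts sign changes, in the manner of Guan \cite{Gu} and Hwang \cite{Hw}.

\begin{proof}[Proof of Theorem \ref{cone}]
The problem defining $F_\Om$ is linear. Hence $F_\Om=\kappa G+R$, where $G$ satisfies \eqref{bc} with $\kappa=1$, the function $G''/p_c$ is affine, and $R(\pm1)=R'(\pm1)=0$.

The function $G$ is positive near both ends of $(-1,1)$. If $G(z_0)\le0$ at an interior point, then $G'$ takes the signs $+,-,+,-$ in this order. So $G''$ takes the signs $-,+,-$, which is impossible because $G''/p_c$ is affine. Thus $G>0$.

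Since $G$ has simple zeros at $\pm1$, the quotient $-R/G$ extends continuously to $[-1,1]$ and vanishes at both ends. Therefore $\kappa_0$ is finite. For $\kappa>0$, we have $F_\Om>0$ on $(-1,1)$ exactly when $\kappa>\kappa_0$.
\end{proof}

\section{Estimates}

\subsection{The $K$-energy on a polytope}

\begin{lem}\label{upper}
Fix a ball $U\Subset P$. There are $c,C>0$ with the following property. If $f$ is convex on $\RR^n$ and $\Delta f\ge\theta\ge0$ on $U$ as distributions, then some symplectic potential $u$ satisfies $|u-u_0-f|\le1$ and
$$\cF(u)\le L(f)-c\log(1+\theta)+C.$$
\end{lem}
\begin{proof}
Let $u=u_0+\tilde f$, where $\tilde f$ is a mollification of $f$ at a small enough scale. Then $\Delta\tilde f\ge\theta$ on the concentric ball of half the radius. The ratio $\det D^2u/\det D^2u_0$ is at least $1+\sum u_0^{ab}\tilde f_{ab}$. This is at least $1$ on $P$, and at least $1+c'\theta$ on the smaller ball.
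\end{proof}

In the next two lemmas $P$ is a polygon and $d=0$.

\begin{lem}\label{lower}
Let $\phi\ge0$ be a nonzero polynomial vanishing to second order on $\partial P$. Every symplectic potential satisfies
$$\int_P\log\det D^2u\le\int_Pu\,\Delta\phi-2\int_P\log\phi .$$
\end{lem}
\begin{proof}
We have $\log\det D^2u\le2\log(\Delta u/2)\le\phi\,\Delta u-2\log\phi$. Integrate by parts twice. There are no boundary terms, since $\nabla u$ grows only logarithmically at $\partial P$.
\end{proof}

The following reduction to chords is essentially due to Donaldson \cite[Section 5]{Do}.

\begin{lem}\label{crease}
Let $K\ge0$ be continuous on $\bar P$. If $L_K$ vanishes on affine functions and $L_K(l_+)\ge0$ for all chords, then $L_K\ge0$ on convex functions.
\end{lem}
\begin{proof}
Let $f$ be convex, and let $E\subset\partial P$ be a finite set containing the vertices. Let $\hat f$ be the largest convex function that is at most $f$ on $E$. It is piecewise affine, and its cells have their vertices in $E$. Each crease is therefore a whole chord, so $\hat f$ is an affine function plus a nonnegative combination of functions $l_+$. Hence $L_K(\hat f)\ge0$.

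As $\hat f\ge f$ and $K\ge0$, we get $L_K(f)\ge-2\int_{\partial P}(\hat f-f)\,d\sigma$. On $\partial P$ the function $\hat f$ interpolates $f$ linearly between the points of $E$. So the right side tends to zero as $E$ becomes dense.
\end{proof}

\subsection{A polygon with a strip of null chords}

That a semistable polygon can be degenerate on an open set was shown in \cite{TZ}. We need a quantitative inequality that survives moving two edges, so we give a polygon for which this can be proved directly.

Let $b=4000$. Let $\Pi$ be the polygon symmetric in both axes whose vertices in the first quadrant are
\begin{gather*}
(1000,4000),\ (2218,2782),\ (3830,767),\ (3857,731),\ (3877,701),\\
(3906,643),\ (3916,613),\ (3924,581),\ (3926,571),\ (3930,547),\\
(3983,176),\ (3984,168),\ (3990,114),\ (3993,84),\ (4000,7).
\end{gather*}
From the top edge to the right edge, the primitive directions are
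$$(1,0),\ (1,-1),\ (4,-5),\ (3,-4),\ (2,-3),\ (1,-2),\ (1,-3),\ \dots,\ (1,-11),\ (0,-1),$$
so $\Pi$ is Delzant. Write $\Pi=\{|x|<b,\ |y|<w(|x|)\}$, and write $d\sigma=\rho(x)\,dx$ on the graph of $w$. Then $\rho=\frac14,\frac13,\frac12$ on the edges with directions $(4,-5),(3,-4),(2,-3)$, and $\rho=1$ elsewhere. Summing over the edges gives
\begin{align*}
7+\int_{1000}^b\rho\,dx&=1770,&\int_{1000}^bw\,dx&=7080000=1770\,b,\\
\int_{1000}^b(b-x)\rho\,dx&=3315869,&\int_{1000}^b(b-x)w\,dx&=13263476000=3315869\,b.
\end{align*}
Thus the measure $\zeta=(b\rho-w)\,dx+7b\,\delta_b$ on $[0,b]$ is zero on $[0,1000]$ and annihilates affine functions.

The density of $\zeta$ is nonnegative on $(1000,2218)$. On $(2218,b)$ it increases from negative to positive values. So $\zeta$ is negative on one interval $(x_1,x_2)$ and nonnegative outside it. Subtracting from a convex function its secant through $x_1$ and $x_2$, we obtain
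\begin{equation}\label{zeta}
\int k\,d\zeta\ge0\qquad\text{whenever $k$ is convex on }[1000,b].
\end{equation}

From now on we allow any rescaling of $\Pi$, and $b$ denotes its half-width. For $0\le e\le b/4000$, set
$$\Pi_e=\Pi\cap\{|y|<b-e\},\qquad w_e=\min(w,b-e),\qquad L^e(f)=2\int_{\partial\Pi_e}f\,d\sigma-\frac2b\int_{\Pi_e}f .$$

\begin{lem}\label{poly}
\begin{enumerate}
\item[(1)] $L^0$ vanishes on affine functions, and on even functions of $x$ that are affine on $[b/4,b]$.
\item[(2)] Let $f$ be convex on $\bar\Pi_e$ and even in $x$ and in $y$, and let $f^0(x)=f(x,0)$. Then
$$L^e(f)\ge\frac1{4000\,b}\int_{\Pi_e}(f-f^0)+\frac2b\int_{\Pi\setminus\Pi_e}f^0 .$$
\end{enumerate}
\end{lem}
\begin{proof}
Both statements are invariant under scaling, so take $b=4000$ and $e\le1$. The density of $d\sigma$ on the graph of $w_e$ is again $\rho$. For $f$ even in both variables,
\begin{equation}\label{quarter}
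\frac b8L^e(f)=\int_0^b\Bigl(b\rho\,f(x,w_e)-\int_0^{w_e}f\,dy\Bigr)dx+b\int_0^7f(b,y)\,dy .
\end{equation}
If $e=0$ and $f$ depends only on $x$, this equals $\int f\,d\zeta$. Together with the symmetry of $\Pi$, this proves (1).

Let $\eta(x)=b-1$ on $[0,1000]$, and let $\eta$ decrease affinely to $\eta(b)=1$. Concavity of $w_e$ gives $1\le\eta\le w_e$. On $[1000,b]$ we have $w\le5000-x$. Hence $w_e-\eta\le999$ everywhere, and $b\rho-w_e+\eta\ge1$.

Fix $x$ and put $k(y)=f(x,y)$, which is convex and nondecreasing for $y\ge0$. Then
$$\int_0^{w_e}k\le\frac\eta2\bigl(k(0)+k(\eta)\bigr)+(w_e-\eta)k(w_e).$$
Therefore
\begin{align*}
b\rho\,k(w_e)-\int_0^{w_e}k
&\ge(b\rho-w_e+\eta)\bigl(k(w_e)-k(\eta)\bigr)+\frac\eta2\bigl(k(\eta)-k(0)\bigr)+(b\rho-w_e)k(\eta)\\
&\ge\frac12\bigl(k(w_e)-k(0)\bigr)+(b\rho-w)k(\eta)+(w-w_e)k(0).
\end{align*}
Also $\int_0^7f(b,y)\,dy\ge7f(b,7/2)\ge7f(b,1)$. Insert these bounds in \eqref{quarter}. The term $\int f(x,\eta(x))\,d\zeta$ is nonnegative by \eqref{zeta}. Finally,
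$$\int_{\Pi_e}(f-f^0)\le4b\int_0^b\bigl(f(x,w_e)-f(x,0)\bigr)dx,$$
and (2) follows.
\end{proof}

In particular, $\Pi$ belongs to case (2) of Theorem \ref{toric}.

\subsection{A polytope with an irrational crease}

Let $\la=(3-\sqrt5)/2$. For $(\alpha,\beta)$ near $(180,29)$, define
\begin{gather*}
\ell_1=1+\beta z,\quad\ell_2=6-5z,\quad\ell_3=3-2z,\quad\ell_4=5-2z,\qquad p=\ell_1\ell_2\ell_3\ell_4,\\
F=z\,(z^2-3z+1)^2(180-\alpha z).
\end{gather*}
We always have $F(0)=0$, $F'(0)=2p(0)$ and $F(\la)=F'(\la)=0$. The values $(180,29)$ give Liu's data \cite[Section 3.1]{TZ}, and we write $F^0$ for $F$ at these values.

Fix a small rational $b$ such that
\begin{equation}\label{b}
\frac p{4000\,b}+F''\ge1\quad\text{on }[0,1]
\end{equation}
for all $(\alpha,\beta)$ near $(180,29)$. For small rational $\ee>0$, let
$$P=\{(x,y,z):\ (x,y)\in\Pi,\ \ 0<z<1,\ \ |y|+z<b+1-\ee\}.$$
This is the prism over $\Pi$ with two upper edges cut off, and it is Delzant. Its slice at height $z$ is $\Pi_{e(z)}$, where $e(z)=(z-1+\ee)_+$. Define
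\begin{align}
L(f)&=2\int_{\partial P}fp\,d\sigma-\int_P\Bigl(\frac2bp-F''\Bigr)f\label{L3}\\
&=\int_0^1p\,L^{e(z)}(f)\,dz+2p(0)\int_\Pi f|_{z=0}+2p(1)\int_{\Pi_\ee}f|_{z=1}+\int_PF''f .\notag
\end{align}

\begin{prop}\label{key}
For every small rational $\ee>0$ there are rational $(\alpha,\beta)=(180,29)+O(\ee)$ such that $L$ vanishes on affine functions and is nonnegative on convex functions. If $f$ is convex and $L(f)=0$, then $f$ is affine on each side of the plane $z=\la$.
\end{prop}

\begin{proof}
Constants in this proof are independent of $\ee$.

\emph{Step 1: the parameters.} Define measures on $[0,1]$ by
\begin{align*}
\nu(k)&=2p(0)k(0)+2p(1)k(1)+\int_0^1F''k\,dz,\\
\Lambda_x(k)&=\int_0^1(w-w_{e(z)})(x)\Bigl(\frac2bp-F''\Bigr)k\,dz-2p(1)(w-w_\ee)(x)\,k(1),
\end{align*}
and put $\Phi_x=w(x)\nu+\Lambda_x$ for $0\le x\le b$. The measure $\Lambda_x$ is supported in $[1-\ee,1]$ and has total variation $O(\ee)$. It is zero for $x\ge b/4+\ee$.

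For a function $k$ of $z$ alone, $L(k)=4\int_0^b\Phi_x(k)\,dx$. The equations $L(1)=L(z)=0$ are affine in $(\alpha,\beta)$, and their coefficients are rational polynomials in $\ee$. At $\ee=0$ they are equivalent to
$$F(1)=180-\alpha=0,\qquad 2p(1)+F'(1)=6(1+\beta)+F'(1)=0 .$$
This system is nondegenerate, with solution $(180,29)$. So for small $\ee$ there is a rational solution $(180,29)+O(\ee)$, which we fix. By symmetry $L(x)=L(y)=0$ as well.

\emph{Step 2: removing $y$.} Let $f$ be smooth, convex, and even in $x$ and $y$. Put $f^0(x,z)=f(x,0,z)$. This function is convex on the whole rectangle $[-b,b]\times[0,1]$, and $f\ge f^0$.

Apply Lemma \ref{poly}(2) to each slice in \eqref{L3}. Use $f\ge f^0$ on the top and bottom facets, and use \eqref{b}. We get
\begin{equation}\label{step2}
L(f)\ge\int_P(f-f^0)+4\int_0^b\Phi_x\bigl(f^0(x,\cdot)\bigr)\,dx .
\end{equation}

\emph{Step 3: the $z$ direction.} Put $a(x)=\Phi_x(1)$ and $a_1(x)=\Phi_x(z)$. Both are $O(\ee)$, and both have integral zero over $[0,b]$. Fix a smooth $\chi\ge0$ of integral one, supported in $(0.6,0.8)$. The functional
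$$k\longmapsto\Phi_x(k)-\int\chi(z)\bigl[a\,k(z)+(a_1-az)k'(z)\bigr]dz$$
vanishes on affine functions. It therefore equals $\int_0^1K_x(s)k''(s)\,ds$, where $K_x(s)$ is its value on $(s-z)_+$, or equivalently on $(z-s)_+$.

For $s\le0.6$, the first of these functions gives $K_x(s)=w(x)F(s)$. For $s\ge0.6$ we use the second. Up to an error of total variation $O(\ee)$, $\Phi_x$ is $w(x)$ times the measure $\nu$ at $(180,29)$. Hence
$$K_x(s)=w(x)F^0(s)+O(\ee)(1-s).$$
Now $w$ has a positive lower bound, $F/F^0\to1$ uniformly on $[0,0.6]$, and $F^0\ge c(1-s)$ on $[0.6,1]$. So for small $\ee$,
\begin{equation}\label{K}
K_x\ge\tfrac12w(x)F^0\quad\text{on }[0,1].
\end{equation}

\emph{Step 4: the $x$ direction.} Put
$$A(x)=\int_x^b(s-x)a(s)\,ds,\qquad B(x,z)=\int_x^b\bigl(a_1(s)-a(s)z\bigr)ds .$$
Since $f^0_x(0,z)=0$ and $\int a=\int a_1=0$, integration by parts gives
$$\int_0^b\bigl[af^0+(a_1-az)f^0_z\bigr]dx=\int_0^b\bigl[Af^0_{xx}+Bf^0_{xz}\bigr]dx .$$
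Clearly $|B|\le C\ee(b-x)$. We claim that $A\ge c\,\ee(b-x)^2$.

As $\ee\to0$, the function $\Lambda_x(1)/\ee$ converges in $L^1$ to $-180\cdot\mathbf 1_{[0,b/4]}$. Because $\int a=0$, it follows that $\nu(1)/\ee\to c_0>0$ and that
$$a/\ee\to a_0=c_0w-180\cdot\mathbf 1_{[0,b/4]}\quad\text{in }L^1.$$
The function $a_0$ is constant on $[0,b/4]$, positive afterwards, and has integral zero. So $\int_x^ba_0>0$ on $(0,b)$, and $A/\ee$ converges uniformly to a function that is positive on $[0,b)$. This proves the claim on $[0,b/2]$. On $[b/2,b]$ we have $a=w\,\nu(1)\ge c\ee$, which proves it there.

Convexity gives $(f^0_{xz})^2\le f^0_{xx}f^0_{zz}$. Hence
$$|Bf^0_{xz}|\le\tfrac12Af^0_{xx}+\frac{B^2}{2A}f^0_{zz}\le\tfrac12Af^0_{xx}+C\ee f^0_{zz}.$$
Since $F^0>0$ on the support of $\chi$, the last term is absorbed by \eqref{K} when $\ee$ is small. With \eqref{step2}, this yields
\begin{equation}\label{final}
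L(f)\ge\int_P(f-f^0)+c\int_0^1\!\!\int_{-b}^b\Bigl(F^0(z)f^0_{zz}+\ee\,\chi(z)(b-|x|)^2f^0_{xx}\Bigr)dx\,dz .
\end{equation}

\emph{Step 5: conclusion.} By dilating and mollifying, \eqref{final} extends to continuous convex functions that are even in $x$ and $y$. The second derivatives are then measures on the open rectangle.

Suppose such a function has $L(f)=0$. Then $f=f^0$, and $f^0_{zz}=0$ away from $z=\la$. By convexity $f^0_{xz}=0$ there too, so $f^0=k_\pm(x)+c_\pm z$ on the two sides of $z=\la$. The last term of \eqref{final} shows that $k_+$ is affine. Continuity along $z=\la$ then shows that $k_-$ is affine.

For a general convex $f$, average over the reflections in $x$ and $y$. This does not change $L(f)$. If a sum of convex functions is affine on a convex set, so is each summand. The proposition follows.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{adm}}

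Suppose $F_\Om\ge0$. For $0<\ee\le\frac12$, the function $F_\ee=(1-\ee)F_\Om+\ee\,p_c\Theta_c$ defines a smooth admissible metric, with potential $\varphi_\ee$. Its scalar curvature $v_\ee=s-F_\ee''/p_c$ converges uniformly to $v_0$. This gives (3).

By \eqref{sub2}, $\varphi_\ee$ minimizes $\mu_{v_\ee}$ among all $S^1$-invariant potentials. By \eqref{admK}, the minimum is $I(F_\ee)$. Since $\log\bigl(F_\Om/(p_c\Theta_c)\bigr)$ is integrable, dominated convergence gives $I(F_\ee)\to I(F_\Om)>-\infty$. For each fixed $\varphi$ we obtain
$$\mu_{v_0}(\varphi)=\lim_{\ee\to0}\mu_{v_\ee}(\varphi)\ge I(F_\Om).$$
Moreover,
$$\mu_{v_0}(\varphi_\ee)-I(F_\ee)=C_1\int_{-1}^1(F_\Om-F_\ee)\Bigl(\frac{p_c}{F_\ee}-\frac1{\Theta_c}\Bigr)dz\longrightarrow0,$$
because the integrand is uniformly bounded and tends to zero almost everywhere. This proves (2) and identifies the infimum.

Suppose instead that $F_\Om$ is negative somewhere. Choose a nonzero smooth $r\ge0$ with compact support in $\{F_\Om<0\}$, and define $\varphi_t$ by $1/\Theta_t=1/\Theta_c+tr$. Then $\mu_{v_0}(\varphi_t)\le-ct$ by \eqref{admK}, so (2) fails. The symplectic potentials are linear in $t$, so $d_2(0,\varphi_t)\le Ct$. Apply \eqref{sub2} with $\psi=\varphi_t$ and let $t\to\infty$. This gives $\|S_\varphi-v_0(m_\varphi)\|_{L^2}\ge c/C$ for every invariant $\varphi$, so (3) fails. \qed

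\subsection{Proof of Theorem \ref{toric}}

Suppose $V(l)<0$. Lemma \ref{upper}, applied to $tl_+$ with $\theta=0$, gives potentials $\varphi_t$ with $\mu(\varphi_t)\le C-ct$. Their $d_1$ and $d_2$ distances from $0$ are $O(1+t)$. This proves the upper bound in (3). As in the previous proof, \eqref{sub2} gives a positive lower bound for the Calabi energy. The lower bound in (3) is \eqref{sub1} at $\varphi=0$.

From now on assume $V\ge0$. By continuity, $L(l)\ge0$ for every affine $l$ with $\min_{\bar P}l=0$. Since $L(1)=0$, it follows that $L$ vanishes on affine functions. As $\bar S>0$, Lemma \ref{crease} gives $L\ge0$ on convex functions.

\emph{Almost constant scalar curvature.} Let $\xi_0\in P$ be the barycenter of $d\sigma$. Let $K_1\ge0$ be a smooth function of mass $2\sigma(\partial P)$, radial about $\xi_0$ and supported in a ball of small radius $r$. Then $L_{K_1}$ vanishes on affine functions. If $f\ge f(\xi_0)=0$ is convex, then $f\le Cr\int_{\partial P}f\,d\sigma$ on that ball. So $L_{K_1}(f)\ge\int_{\partial P}f\,d\sigma$ when $r$ is small.

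For $0<\ee<1$, Theorem \ref{CLS} now applies to $K_\ee=(1-\ee)\bar S+\ee K_1$. It gives a symplectic potential $u_\ee\ge u_\ee(\xi_0)=0$ with scalar curvature $K_\ee$. Hence the infimum of the Calabi energy is zero.

The identity $L_{K_\ee}(u_\ee)=2|P|$ gives
$$\int_Pu_\ee\le C\int_{\partial P}u_\ee\,d\sigma\le C/\ee .$$
So the corresponding K\"ahler potential $\varphi_\ee$ has $d_1(0,\varphi_\ee)\le C/\ee$. By \eqref{sub1}, every K\"ahler potential satisfies
\begin{equation}\label{all}
\mu(\varphi)\ge\mu(\varphi_\ee)-C\ee\,d_1(0,\varphi)-C .
\end{equation}
Lemma \ref{lower} with $\phi=\ee\prod h_j^2$ shows that $\cF(u_\ee)\ge2|P|\log\ee-C$. Taking $\ee=1/R$ in \eqref{all}, we get $\mathbf m(R)\ge-C\log R$.

For the remaining statements, normalize $|\nabla l|=1$. The function $V$ is continuous and semialgebraic, because the vertices of $\bar P\cap\{l\ge0\}$ are piecewise rational functions of $l$.

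\emph{Finitely many null chords.} Let $\psi$ be the product of the $h_j$ and of the defining functions of the null chords. On the compact semialgebraic set $\{(l,\xi):\xi\in\bar P,\ l(\xi)=0\}$, the condition $V(l)=0$ implies $\psi(\xi)=0$. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} therefore gives an even $q\ge2$ such that $\psi(\xi)^q\le CV(l)$ on this set.

Put $\phi=c\,\psi^q$ with $c>0$ small. Then $K=\bar S+\Delta\phi$ is positive, $L_K$ vanishes on affine functions, and for every chord
$$L_K(l_+)=V(l)-\int_{P\cap\{l=0\}}\phi\,ds\ge0 .$$
Lemma \ref{crease} gives $L(u)\ge\int_Pu\,\Delta\phi$. Lemma \ref{lower} then gives $\cF(u)\ge2\int_P\log\phi>-\infty$ for every symplectic potential. Letting $\ee\to0$ in \eqref{all} proves (1).

\emph{Infinitely many null chords.} An infinite semialgebraic set contains a smooth immersed arc. So there is such an arc $l_s$, $|s|\le s_0$, of null chords. The function $\partial_sl_s|_{s=0}$ is not a multiple of $l_0$, since it is nonzero and $|\nabla l_s|=1$. It is therefore nonzero at some interior point of the chord $l_0=0$, and the chords foliate a neighborhood of that point.

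The convex function $f=\int(l_s)_+\,ds$ has $L(f)=0$. By the coarea formula, $\Delta f\ge c>0$ on a ball. Lemma \ref{upper}, applied to $tf$, gives $\mathbf m(R)\le-c\log R$ for large $R$. \qed

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: the manifold.} Fix the data of Proposition \ref{key}. Since $p$ has simple roots $r_i$ and $\deg F''=\deg p$, partial fractions give a constant $\bar S$ with
$$\frac2bp-F''=\Bigl(\bar S-\sum_{i=1}^4\frac{\tau_i}{\ell_i}\Bigr)p,\qquad
\tau_i=\frac{F''(r_i)}{\prod_{j\ne i}\ell_j(r_i)}\in\QQ .$$
At $(\alpha,\beta)=(180,29)$ the roots are $-\frac1{29},\frac65,\frac32,\frac52$, and
$$F''/180=-30z^4+140z^3-204z^2+102z-14 .$$
The numerators have signs $-,-,+,-$ and the denominators have signs $+,+,-,+$. So all $\tau_i$ are negative when $\ee$ is small.

Choose positive integers $t_i$ such that $t_i\ell_i$ has integer coefficients and $t_i\tau_i/4\in\ZZ$. Choose curves $\Sigma_i$ of genus $\gamma_i=1-t_i\tau_i/4\ge2$. If $N>7$, add $N-7$ curves of genus two with $\ell_i=t_i=1$; this only changes $\bar S$. Put $d=N-3$.

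Let $X\to\Sigma$ be the resulting toric bundle with fibre polytope $P$. Its functional \eqref{L} is \eqref{L3}. Concretely, choose line bundles $\mathcal M_i,\cL_i$ on $\Sigma_i$ of degrees $t_i\ell_i(0)$ and $t_i\ell_i'$, and let $M=\PP(\cO\oplus\cL)\to\Sigma$ with $\cL=\boxtimes\cL_i$. Let $Y$ be the toric surface of $\Pi$. Then $X$ is the blow-up of $Y\times M$ along the two subvarieties corresponding to the edges that were cut off. For sufficiently divisible $k$, the polarization $H$ satisfies
$$H^0(X,kH)=\bigoplus_{m\in k\bar P\cap\ZZ^3}V_{k,m},\qquad
V_{k,m}=H^0\bigl(\Sigma,\boxtimes_i(\mathcal M_i^k\otimes\cL_i^{m_3})\bigr).$$

Holomorphic vector fields on $X$ descend to $Y\times M$. All boundary curves of $Y$ have negative self-intersection, so every vector field on $Y$ comes from its torus. The base $\Sigma$ has no vector fields. Also $H^0(\Sigma,\cL^{\pm1})=0$, because the $\cL_i$ have degrees of both signs. Hence $\Aut^0(X)=(\CC^*)^3$.

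\emph{Step 2: the $K$-energy is unbounded.} Let $k_*(x)\ge0$ be smooth, even and convex, with $k_*''$ supported in $(-b/4,b/4)$ and $k_*''\ge1$ near $0$. For small $\delta>0$, let
$$f_\delta=\bigl(\la-z+\delta k_*(x)\bigr)_+ .$$
The part of \eqref{L3} coming from $z\le\la$ is
$$\int_0^\la p\,L^0(f_\delta)\,dz+\int_\Pi\Bigl(2p(0)f_\delta|_{z=0}+\int_0^\la F''f_\delta\,dz\Bigr).$$
The first term vanishes by Lemma \ref{poly}(1). The second vanishes because $f_\delta$ is affine in $z$ there, $F(0)=F(\la)=F'(\la)=0$, and $F'(0)=2p(0)$.

In the region $z>\la$, the function $f_\delta$ is $O(\delta)$ and is supported in a layer of thickness $O(\delta)$. Hence $L(f_\delta)=O(\delta^2)$. On a fixed ball in $\{z<\la\}$ we have $\Delta f_\delta\ge\delta$. Lemma \ref{upper}, applied to $\delta^{-2}f_\delta$, gives symplectic potentials with
$$\cF\le C-c\log(1/\delta).$$
This proves (2).

\emph{Step 3: a convex function from a test configuration.} The use of concave transforms here is in the spirit of \cite{Sz2}. A normal ample equivariant test configuration defines a finitely generated, multiplicative, decreasing $\ZZ$-filtration of $\bigoplus_{k_0|k}H^0(X,kH)$, for some $k_0$; see \cite{BHJ}. The filtration respects the spaces $V_{k,m}$, and its jumping numbers are $O(k)$.

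Let $W(k,m)$ be minus the sum of the jumping numbers on $V_{k,m}$, and let $W(k)=\sum_mW(k,m)$. Write
$$h^0(kH)=a_0k^N+a_1k^{N-1}+\cdots,\qquad W(k)=b_0k^{N+1}+b_1k^N+\cdots.$$
Up to a positive factor, $\DF=b_1-a_1b_0/a_0$.

For rational $\xi\in\bar P$, the ring $\bigoplus_kV_{k,k\xi}$ inherits a finitely generated filtration. This is a test configuration $\mathcal X_\xi$ for a polarization of $\Sigma$. Define
$$f(\xi)=\lim_{k\to\infty}\frac{W(k,k\xi)}{k\dim V_{k,k\xi}} .$$

Use the lexicographic valuation at a point of $\Sigma$, in product coordinates. The Okounkov body at $\xi$ is the box $\prod[0,t_i\ell_i(\xi)]$. By \cite{BC}, $-f(\xi)$ is the average over this box of the concave transform $G_\xi$ of the filtration. Multiplying sections shows that $G_\xi(\theta)$ is jointly concave in $(\xi,\theta)$, for rational $\xi$. Now
$$-f(\xi)=\int_{(0,1)^d}G_\xi\bigl(\vartheta_1t_1\ell_1(\xi),\dots,\vartheta_dt_d\ell_d(\xi)\bigr)\,d\vartheta ,$$
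and the argument of $G_\xi$ is affine in $\xi$. So $f$ is convex on the rational points of $\bar P$.

The associated graded ring is finitely generated. Hence the generating series of $W(k,m)$ is a Laurent polynomial divided by a product of factors $1-\mathbf t^{\mathbf a}$. The theory of vector partition functions \cite{Stu} then provides an integer $r$ and finitely many rational planes dividing $P$ into open chambers, with the following property. On each chamber $W(k,m)$ agrees with a polynomial in $(k,m)$, provided that $r$ divides $k$ and $m$, that $m/k$ stays in a compact subset of the chamber, and that $k$ is large. This polynomial has degree at most $d+1$.

It follows that $pf$ is polynomial on each chamber. So $f|_P$ extends to a continuous convex function $\hat f$ on $\bar P$. Convexity gives $f\ge\hat f$ at rational boundary points.

\emph{Step 4: the Donaldson--Futaki invariant.} Put
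$$E(k,m)=W(k,m)-k\,\hat f(m/k)\dim V_{k,m}.$$
We claim that $E(k,m)\ge0$ for all large $k$ and all $m$.

A curve of genus $\gamma\ge2$ embedded by a complete linear system of degree at least $2\gamma+1$ is Chow stable \cite{Mu}. Chow stable varieties have balanced embeddings, and balanced varieties are Chow semistable \cite{Zh}. A Segre product of balanced embeddings is balanced. Hence $\Sigma$, embedded by $V_{k,m}$, is Chow semistable for large $k$, uniformly in $m$.

Consider the filtration of $\bigoplus_jV_{jk,jm}$ generated by the given filtration of $V_{k,m}$. By Mumford's numerical criterion, its asymptotic average jumping number per unit degree is at least $-W(k,m)/\dim V_{k,m}$. It is contained in the given filtration, whose asymptotic average is $-kf(m/k)$. This proves the claim.

Now let $m/k$ stay in a compact subset of a chamber. If $r$ divides $k$ and $m$, then
$$E(k,m)=k^dE_1(m/k)+O(k^{d-1}).$$
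Here $E_1\ge0$ is continuous on the chamber, and at rational $\xi$ it is the Donaldson--Futaki invariant of $\mathcal X_\xi$.

For any other residue class modulo $r$, fix a nonzero section in some $V_{k_1,m_1}$ with $(k_1,m_1)$ in that class. Multiplication by this section embeds $V_{k-k_1,m-m_1}$ in $V_{k,m}$ with codimension $O(k^{d-1})$. It lowers filtration levels by at most a constant. So
$$W(k,m)\le W(k-k_1,m-m_1)+O(k^d),$$
and $E=O(k^d)$ in that class too. Since $E=O(k^{d+1})$ everywhere, we conclude that $\sum_mE(k,m)=o(k^{N+1})$.

Put $t=\prod t_i$. Riemann--Roch gives $\dim V_{k,m}=\prod_i\bigl(kt_i\ell_i(m/k)+1-\gamma_i\bigr)$. Apply the Euler--Maclaurin formula on each chamber. For divisible $k$,
$$\sum_m\hat f(m/k)\dim V_{k,m}=tk^N\!\int_P\hat fp+\frac{tk^{N-1}}4\Bigl(2\int_{\partial P}\hat fp\,d\sigma+\int_P\sum_i\frac{\tau_i}{\ell_i}\hat fp\Bigr)+O(k^{N-2}).$$
With $1$ in place of $\hat f$, this gives $a_1/a_0=\bar S/4$. Therefore
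\begin{equation}\label{DF}
\DF=\frac t4L(\hat f)+\lim_{k\to\infty}k^{-N}\sum_mE(k,m)\ \ge\ \frac t4L(\hat f)+r^{-3}\int_PE_1 .
\end{equation}
By Proposition \ref{key}, $\DF\ge0$.

\emph{Step 5: the case of equality.} Suppose $\DF=0$. Then $L(\hat f)=0$, $E_1=0$, and $\sum_mE(k,m)=o(k^N)$.

By Proposition \ref{key}, $\hat f$ is affine on both sides of the plane $z=\la$. Since $\la$ is irrational, some chamber meets both sides. On that chamber $\hat f$ is a rational function, so the two affine pieces agree. Thus $\hat f$ is affine.

The base $\Sigma$ has no vector fields, and it has a constant scalar curvature metric in every product class. So it is $K$-stable \cite{St,BDL}. Hence, for rational $\xi$ in a chamber, the normalization of $\mathcal X_\xi$ is trivial, and its Duistermaat--Heckman measure is the point mass at $-\hat f(\xi)$. The top of the support of this measure bounds all normalized jumping numbers \cite[Section 5]{BHJ}. So whenever $m/k$ lies in a chamber, every jumping number on $V_{k,m}$ is at most $-k\hat f(m/k)$.

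Jumping numbers are integers. Writing $\{\cdot\}$ for the fractional part, we obtain
$$E(k,m)\ge\{-k\hat f(m/k)\}\dim V_{k,m}.$$
Suppose the linear part of $\hat f$ is not integral. Then in some coordinate direction, of any two adjacent lattice points, one has fractional part at least a fixed $c>0$. This gives $\sum_mE\ge c'k^N$, a contradiction. So the linear part of $\hat f$ is a cocharacter of $\Aut^0(X)$.

Twist the $\CC^*$-action of the test configuration by this cocharacter, so that $\hat f$ becomes constant. Apart from a proportion tending to zero, the normalized jumping numbers are at most $-\hat f$, and their average tends to $-\hat f$. The Duistermaat--Heckman measure is therefore a point mass. A normal ample test configuration with this property is trivial \cite{BHJ}. Hence the original configuration is a product. Conversely, product configurations have $\DF=0$, because $L$ vanishes on affine functions. This proves (1). \qed

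\begin{rem}
If $f$ is smooth, convex and not affine on the polytope of $X$, then $L(f)>0$ by Proposition \ref{key}, so $\cF(u_0+tf)\to+\infty$. Thus the $K$-energy of $X$ tends to $+\infty$ along each of these geodesic rays, although it has no lower bound. In the example of \cite{TZ}, by contrast, a single smooth ray exhibits the unboundedness.
\end{rem}

\end{document}
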